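\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\git}{/\!\!/}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Reductive quotients of log canonical singularities}
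\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quotient of a complex affine variety of log canonical type by a reductive group is of log canonical type, and we deduce the same statement for good moduli spaces of algebraic stacks. Both follow from a global theorem, which also shows that every GIT quotient of a projective variety of Calabi--Yau type is of Calabi--Yau type. The boundary is not assumed to be invariant, and there is no hypothesis on stabilizers or on the canonical class of the quotient. The proof exhibits the quotient as the base of a log Calabi--Yau fibration, by varying the stability condition on the product with an auxiliary Fano variety, and then applies the b-semiampleness theorem of Bakker, Filipazzi, Mauri and Tsimerman.
\end{abstract}

\maketitle

In \cite{HR}, Hochster and Roberts proved that the quotient of a smooth complex affine variety by a reductive group is Cohen--Macaulay, and Boutot \cite{Bou} later showed that rational singularities pass to such quotients. For the singularities of the minimal model program, one must allow for the fact that the quotient is rarely $\bQ$-Gorenstein. A normal variety $X$ is of \emph{klt type}, respectively of \emph{lc type}, if there is an effective $\bQ$-divisor $B$ such that $(X,B)$ is Kawamata log terminal, respectively log canonical.

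Braun, Greb, Langlois and Moraga \cite{BGLM} proved that reductive quotients preserve klt type. Zhuang \cite{Zh} extended this to all pure subrings, building on the $\bQ$-Gorenstein case due to Schoutens \cite{Sch}, and he asked for the log canonical analog. For rings of invariants, which are the motivating examples of pure subrings, the problem is the following.

\begin{question}
If a reductive group $G$ acts on an affine variety $X$ of lc type, is $X\git G=\Spec \cO(X)^G$ of lc type?
\end{question}

The strongest previous results that we know of are due to Godfrey and Murayama \cite{GM}. They imply that $X\git G$ is Du Bois, and that it is log canonical if its canonical divisor is Cartier. Takagi and Yamaguchi \cite{TY} have treated pairs of plt type. Our main goal is to answer the question in general.

\begin{thmx}[Corollary \ref{C:affine}]\label{T:A}
Let a reductive group $G$ act on a complex affine variety $X$ of lc type. Then $X\git G$ is of lc type. In particular, it is log canonical whenever it is $\bQ$-Gorenstein.
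\end{thmx}

The same holds for good moduli spaces of algebraic stacks (Corollary \ref{C:gms}). Our method uses the group in an essential way, and it does not settle Zhuang's question for arbitrary pure subrings.

Theorem \ref{T:A} is a special case of a global statement. A \emph{Calabi--Yau (CY) pair} is a log canonical pair $(X,B)$ with $B\geq0$ and $K_X+B\sim_\bQ0$. We do not require $X$ to be proper. We say that $X$ is of \emph{CY type} if such a $B$ exists. An affine variety is of CY type if and only if it is of lc type.

\begin{thmx}[Theorem \ref{T:main}]\label{T:B}
Let a reductive group $G$ act on a variety $X$ of CY type that is projective over an affine variety. If a non-empty invariant open subset of $X$ has a quasi-projective good quotient $Y$, then $Y$ is of CY type.
\end{thmx}

In particular, GIT quotients of projective varieties of CY type are of CY type, for every linearization. The proof has four steps.

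\begin{enumerate}
\item \textit{An invariant boundary:} The boundary $B$ can not always be chosen to be invariant. For instance, the affine cone over the Segre embedding of $\bP^1\times\bP^2$ is not $\bQ$-Gorenstein, and it has no divisor invariant under $\GL_2\times\GL_3$. We therefore replace $X$ by $X\times P$, where $P$ is the linear system spanned by the translates of a multiple of $B$, and we use the universal divisor as a boundary (Proposition \ref{P:universal}).

\item \textit{Removing stabilizers:} We multiply further by copies of the wonderful compactification of a group $\PGL_n\supset G$. Giving its boundary divisors small general coefficients changes the log anticanonical linearization so that all semistable points have finite stabilizers (Proposition \ref{P:generic}). These divisors come from another factor of the product, so adding them preserves log canonicity.

\item \textit{Changing the quotient:} The log anticanonical quotient carries a CY pair. We encode this pair in a pluricanonical form and transport it to a second, birational, quotient that is projective over $Y$.

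\item \textit{Descent to the base:} The canonical bundle formula and the b-semiampleness theorem of \cite{BFMT} then produce a CY pair on $Y$.
\end{enumerate}

\subsubsection*{Comparison with other approaches}

The proofs in the klt case rely on tools that are missing for log canonical singularities. Both \cite{BGLM} and \cite{Zh} use finite generation of divisorial algebras, which can fail in the log canonical case. The argument of \cite{Sch} uses reduction modulo $p$, and it is only conjectured that log canonical singularities are of dense $F$-pure type. Our argument needs neither tool, and it gives another proof of the main theorem of \cite{BGLM}. One case of Theorem \ref{T:B}, that a Mori dream space with log canonical Cox ring is of CY type, is due to Kawamata and Okawa \cite{KO}.

Multiplying by a flag variety in order to remove strictly semistable points is a standard device, used for example in \cite{Tel}. Quotients of the product with a group compactification are algebraic forms of Woodward's non-abelian symplectic cut \cite{Woo,MT}. Replacing a boundary with a linear system is an idea of de Fernex and Hacon \cite{dFH}. The point of our construction is that the perturbed linearization is still the log anticanonical class of an invariant log canonical pair.

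\subsection*{Notation}

We work over $\bC$, and varieties are irreducible. Reductive groups need not be connected. We follow \cite{KM} for singularities of pairs, and $\Nklt(X,B)$ denotes the non-klt locus. A \emph{divisor over $X$} is a divisorial valuation of $\bC(X)$ with a center on $X$. A \emph{contraction} is a projective morphism $f:Z\to Y$ of normal varieties with $f_*\cO_Z=\cO_Y$.

A \emph{good quotient} is an invariant affine morphism $\pi:V\to Y$ with $\cO_Y=(\pi_*\cO_V)^G$. It is \emph{geometric} if its fibers are orbits. We write line bundles additively. Canonical sheaves carry their natural linearization. For an invariant effective divisor $D$, the sheaf $\cO(D)$ is linearized so that its canonical section is invariant.

\section{Calabi--Yau pairs and pluricanonical forms}

In this section we recall how CY pairs behave under birational maps, quotients with finite stabilizers, and fibrations.

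\subsection{Log discrepancies of a form}

Let $X$ be a normal variety. By a \emph{form} on $X$ we mean a non-zero rational section $\omega$ of $\cO(MK_X)$ for some $M>0$. It depends only on the function field. For a divisorial valuation $E$ of $\bC(X)$ we define
\[
A_\omega(E)=1+\tfrac1M\ord_E(\omega),
\]
where the order is computed on any normal model on which $E$ is a divisor. We also put $B_{X,\omega}=-\frac1M\dv_X(\omega)$.

Then $K_X+B_{X,\omega}\sim_\bQ0$, and $A_\omega(E)$ is the log discrepancy of $(X,B_{X,\omega})$ along any divisor $E$ over $X$. So $\omega$ defines a CY pair on $X$ if and only if
\[
B_{X,\omega}\geq0\quad\text{and}\quad A_\omega(E)\geq0\text{ for every divisor $E$ over $X$.}
\]
The number $A_\omega(E)$ does not depend on the model. This will allow us to check the two conditions on different models.

\subsection{Quotients with finite stabilizers}

Let a reductive group $G$ act generically freely on a normal variety $W$, and let $\omega$ be an invariant form of even degree $M$. Let $\xi$ be the wedge product of the vector fields on $W$ given by a basis of $\operatorname{Lie}G$. The group acts on $\xi$ through $\pm1$. So contracting $\omega$ with $\xi^{\otimes M}$ gives the pullback of a unique form $\bar\omega$ of the field $\bC(W)^G$.

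\begin{lem}\label{L:slice}
Let $W'\subset W$ be a non-empty invariant open subset with finite stabilizers and with a geometric good quotient $q:W'\to Z$.
\begin{enumerate}
\item If $B_{W',\omega}\geq0$, then $B_{Z,\bar\omega}\geq0$.
\item If $(W',B_{W',\omega})$ is lc, then so is $(Z,B_{Z,\bar\omega})$, and its non-klt locus is $q(\Nklt(W',B_{W',\omega}))$.
\item On the locus where $G$ acts freely, $q$ is smooth and $B_{W',\omega}=q^*B_{Z,\bar\omega}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w\in W'$ have stabilizer $\Gamma$. Luna's slice theorem \cite{Lu} gives a $\Gamma$-invariant locally closed affine subset $R\ni w$ such that $G\times R\to W'$ and $R/\Gamma\to Z$ are \'etale. In particular $R$ is normal.

The pullback of $\omega$ to $G\times R$ is invariant. It is therefore the product of the $M$-th power of a left invariant volume form on $G$ and a form $\omega_R$ on $R$. By the definition of $\bar\omega$, the form $\omega_R$ is a constant multiple of the pullback of $\bar\omega$. Hence $B_{W',\omega}$ pulls back to $G\times B_{R,\omega_R}$, and the finite morphism
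\[
(R,B_{R,\omega_R})\longrightarrow(R/\Gamma,B_{R/\Gamma,\bar\omega})
\]
is crepant. This gives (3), and it gives (2) by \cite[Prop.~5.20]{KM}. If a prime divisor of $R$ has coefficient $b\geq0$ and ramification index $r$, its image has coefficient $1-(1-b)/r\geq0$. This gives (1).
\end{proof}

\subsection{The canonical bundle formula}

Let $f:Z\to Y$ be a contraction with $Y$ quasi-projective, and let $\omega$ define a CY pair on $Z$. For a divisor $Q$ over $Y$, define $b_Q\leq1$ by
\begin{equation}\label{E:disc}
1-b_Q=\min_E\frac{A_\omega(E)}{e(E/Q)}.
\end{equation}
Here $E$ ranges over the divisors over $Z$ whose valuation restricts on $\bC(Y)$ to a positive multiple $e(E/Q)\cdot\ord_Q$. The right side is the log canonical threshold of the pullback of $Q$ over the generic point of $Q$.

On a projective birational model $Y'\to Y$, the divisor $B^{\rm disc}_{Y'}=\sum_{Q\subset Y'}b_QQ$ is the \emph{discriminant}, and $-(K_{Y'}+B^{\rm disc}_{Y'})$ is the \emph{moduli part}. We refer to \cite{Amb,FG} for the general theory.

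The b-semiampleness conjecture of Prokhorov and Shokurov was proved in \cite{BFMT}. It states that the moduli b-divisor of an lc-trivial fibration is b-semiample, provided that the boundary is effective over the generic point of the base. Applied to a compactification of $f$, with the boundary defined by $\omega$, it gives the following.

\begin{thm}[\cite{BFMT}]\label{T:BFMT}
There is a projective resolution $Y'\to Y$ such that $B^{\rm disc}_{Y'}$ has simple normal crossing support and $-(K_{Y'}+B^{\rm disc}_{Y'})$ is semiample.
\end{thm}

We use it through the following standard consequence.

\begin{cor}\label{C:cbf}
There is a CY pair $(Y,B_Y)$ with $B_Y\geq B_Y^{\rm disc}$ and $\Nklt(Y,B_Y)\subset f(\Nklt(Z,B_{Z,\omega}))$.
\end{cor}

\begin{proof}
Choose a general effective $\bQ$-divisor $H\sim_\bQ-(K_{Y'}+B^{\rm disc}_{Y'})$ with coefficients less than $1$. Then $B'=B^{\rm disc}_{Y'}+H$ has simple normal crossing support and coefficients at most $1$, and $K_{Y'}+B'\sim_\bQ0$. Let $B_Y$ be the pushforward of $B'$. Then $K_Y+B_Y\sim_\bQ0$, and $(Y',B')$ is the crepant pullback of $(Y,B_Y)$. So $(Y,B_Y)$ is lc.

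Any prime divisor $Q\subset Y$ is dominated by a prime divisor $E\subset Z$, and $A_\omega(E)\leq1$. So $b_Q\geq0$, and $B_Y$ is effective. Finally, $\Nklt(Y,B_Y)$ is the union of the images of those $Q\subset Y'$ with $b_Q=1$. By \eqref{E:disc}, each of these is dominated by some $E$ with $A_\omega(E)=0$.
\end{proof}

\section{An auxiliary Fano variety}

Throughout this section $G$ is a reductive group.

\subsection{Making the boundary invariant}\label{S:universal}

Let $G$ act on $X$, and let $(X,B)$ be a CY pair. Choose $m\geq2$ and a section $s\in H^0(X,\cO(-mK_X))$ whose divisor is $mB$. The action of $G$ on this space of sections is locally finite, so the translates of $s$ span a finite-dimensional representation $\Lambda$.

Let $P$ be the projective space of lines in $\Lambda$, and let $H=\cO_P(1)$ with its natural linearization. The inclusion of $\Lambda$ defines an invariant section $s_{\rm un}$ of $\cO(-mK_X)\boxtimes H$. We write $\cB\subset X\times P$ for its divisor, and we define
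\[
N=\bigcap_{g\in G}g\cdot\Nklt(X,B).
\]

\begin{prop}\label{P:universal}
The pair $(X\times P,\frac1m\cB)$ is lc, and it is klt away from $N\times P$. If $\Delta\leq B$ is an invariant $\bQ$-divisor, then $\frac1m\cB\geq\Delta\times P$.
\end{prop}

\begin{proof}
The divisor $mK_{X\times P}+\cB$ is linearly equivalent to the pullback of $mK_P+H$, so it is Cartier.

On any resolution $\mu:X'\to X$, the elements of $\Lambda$ are rational sections of $\cO(-mK_{X'})$. Choose $\mu$ so that their divisors have the form $\Phi+M_t$, for $t\in P$, where $\{M_t\}$ is a base point free linear system and $\Phi$ is a fixed divisor with simple normal crossing support. The divisor $\Phi$ need not be effective.

For $t=[gs]$, the divisor $\frac1m(\Phi+M_t)$ is the crepant pullback of the lc boundary $gB$. So the coefficients of $\frac1m\Phi$ are at most $1$, and any component with coefficient $1$ maps into $g\cdot\Nklt(X,B)$ for every $g$.

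The crepant pullback of $\frac1m\cB$ to $X'\times P$ is $\frac1m(\Phi\times P+\mathcal M)$, where $\mathcal M$ is the universal member of $\{M_t\}$. Because this system is free, $\mathcal M$ is a bundle of hyperplanes over $X'$, or it is empty if $P$ is a point. So $\Phi\times P+\mathcal M$ has simple normal crossing support. As $1/m<1$, the first claim follows.

For the second claim, the divisor of each $gs$ is at least $m\Delta$. The same then holds for every non-zero element of $\Lambda$.
\end{proof}

The linearized $\bQ$-line bundle
\begin{equation}\label{E:A}
A=-K_P-\tfrac1mH
\end{equation}
is ample, since it is the multiple $\dim\Lambda-1/m$ of the hyperplane class.

\subsection{Removing positive-dimensional stabilizers}\label{S:generic}

Fix a closed embedding $G\subset\PGL_n$ with $n\geq2$. Let $S$ be the wonderful compactification of $\PGL_n$, also known as the space of complete collineations, and let $G$ act on $S$ by left multiplication. We need the following facts, for which we refer to \cite[Sect.~6.1]{BK}.
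\begin{itemize}
\item $S$ is a smooth Fano variety, and $S\setminus\PGL_n=D_1\cup\dots\cup D_{n-1}$ is a simple normal crossing divisor with invariant components.
\item The invariant volume form on $\PGL_n$ has a pole along every $D_i$. Thus $-K_S\cong\cO(\sum c_iD_i)$ equivariantly, with all $c_i\geq1$.
\end{itemize}

Let $P$ and $A$ be as above. For an integer $k\geq1$ and for $\epsilon\in\bQ_{>0}^{n-1}$, put
\[
F=P\times S^k\times S,\qquad L_\epsilon=A\boxtimes(-K_S)^{\boxtimes k}\boxtimes\Big(-K_S-\sum_i\epsilon_iD_i\Big).
\]
From now on $D_i$ also denotes its pullback from the last factor, so that
\begin{equation}\label{E:L}
L_\epsilon=-K_F-\tfrac1mH-\sum_i\epsilon_iD_i.
\end{equation}
This is ample when $\epsilon$ is small.

Let $V$ be a normal $G$-variety with a good quotient $\pi:V\to Y$. For an affine open $Y'\subset Y$, the variety $\pi^{-1}(Y')\times F$ is projective over an affine variety, and we can form its semistable locus and GIT quotient with respect to $L_\epsilon$. These glue to an open subset $(V\times F)^{\rm ss}$ and a good quotient
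\[
(V\times F)^{\rm ss}\longrightarrow Z_V=\Proj_Y\bigoplus_{j}\big(\pi_*\cO_V\otimes H^0(F,jL_\epsilon)\big)^G,
\]
where $j$ ranges over the non-negative multiples of a sufficiently divisible integer. The scheme $Z_V$ is projective over $Y$.

\begin{prop}\label{P:generic}
For $k$ sufficiently large, the following hold.
\begin{enumerate}
\item For all small $\epsilon$, the $L_\epsilon$-semistable locus $F^{\rm ss}\subset F$ is non-empty.
\item For all small $\epsilon$ and every $V$ as above, $(V\times F)^{\rm ss}$ contains $V\times F^{\rm ss}$, and $Z_V\to Y$ is a contraction.
\item For each $V$, there are finitely many proper affine subspaces of $\bQ^{n-1}$ such that, for small $\epsilon$ outside them, every point of $(V\times F)^{\rm ss}$ has finite stabilizer. In this case $Z_V$ is a geometric quotient.
\end{enumerate}
\end{prop}

We prove this after recording the property of $S$ on which it depends.

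\begin{lem}\label{L:weights}
If a non-trivial torus $T'\subset G$ fixes a point $x\in S$, then $T'$ acts non-trivially on the fiber $\cO(D_i)|_x$ for some $i$.
\end{lem}

\begin{proof}
Let $C$ be the connected component of $S^{T'}$ through $x$. It is smooth, and $T_xC=(T_xS)^{T'}$. The action on $\PGL_n$ is free, so $C$ is contained in some $D_i$. Hence $(T_xS)^{T'}\subset T_xD_i$, and the normal line $T_xS/T_xD_i=\cO(D_i)|_x$ has non-zero weight.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:generic}]
\textit{Claim (1):} Let $D=\sum c_iD_i$. Choose $a>0$ such that $aA$ is a line bundle with a non-zero section, and such that
\[
H^0(S,aD)^{\otimes k}\longrightarrow H^0(S,kaD)
\]
is surjective for all $k\geq1$. The increasing union of the spaces $H^0(S,kaD)$ is $\cO(\PGL_n)$. This surjects equivariantly onto $\cO(G)$, so it contains every irreducible representation of $G$. Hence $H^0(P,aA)\otimes H^0(S,kaD)$ has a non-zero invariant vector for $k\gg0$.

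By reductivity, this vector lifts to a non-zero invariant section of $a\big(A\boxtimes(-K_S)^{\boxtimes k}\big)$. On the last factor, $-K_S-\sum\epsilon_iD_i$ is the class of the invariant effective $\bQ$-divisor $\sum(c_i-\epsilon_i)D_i$. So a multiple of $L_\epsilon$ has a non-zero invariant section.

\medskip\noindent
\textit{Claim (2):} Invariant sections on $F$ pull back to $V\times F$, which gives the inclusion. It follows that $Z_V$ is a non-empty normal variety that dominates $Y$.

To compute the pushforward of $\cO_{Z_V}$, we may assume that $Y$ is affine. A regular function on $Z_V$ is an invariant rational function on $V\times F$ that is integral over $\cO(Y)$. It is regular on $V\times F$ by normality. As $F$ is projective, it lies in $\cO(V)^G=\cO(Y)$.

\medskip\noindent
\textit{Claim (3):} Fix a maximal torus $T\subset G$. Only finitely many subtori $T'\subset T$ occur as the identity component of the $T$-stabilizer of a point of $V\times F$. Consider a non-trivial one, and a connected component $C$ of $F^{T'}$. The weight of $T'$ on $L_\epsilon|_C$ has the form
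\[
\chi_C-\sum_i\epsilon_i\chi_{C,i}\in\operatorname{Hom}(T',\mathbb G_m)_\bQ,
\]
where $\chi_C$ is independent of $\epsilon$, and $\chi_{C,i}$ is the weight of $\cO(D_i)|_C$. By Lemma \ref{L:weights}, some $\chi_{C,i}$ is non-zero. So this weight vanishes only when $\epsilon$ lies in a proper affine subspace. We choose $\epsilon$ outside these finitely many subspaces.

Suppose that a closed orbit in $(V\times F)^{\rm ss}$ has infinite stabilizer. This stabilizer is reductive by Matsushima's theorem, so it contains a non-trivial torus. Hence the orbit contains a point $x$ whose $T$-stabilizer has non-trivial identity component $T'$. Over an affine open subset of $Y$, some invariant section of a multiple of $L_\epsilon$ does not vanish at $x$. So $T'$ has weight zero on $L_\epsilon|_x$, which contradicts the choice of $\epsilon$.

Thus every closed orbit in $(V\times F)^{\rm ss}$ has dimension $\dim G$. An orbit that is not closed would have a closed orbit of smaller dimension in its closure. So all orbits are closed, and all stabilizers are finite.
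\end{proof}

\section{The main theorem}

Let a reductive group $G$ act on a normal variety $X$ that is projective over an affine variety. Then $X_0=\Spec H^0(X,\cO_X)$ is a normal affine $G$-variety, and $X\to X_0$ is projective. We write $Y_0=X_0\git G$, and we let $\rho:X\to Y_0$ be the induced morphism.

\begin{thm}\label{T:main}
Let $(X,B)$ be a CY pair, where $B$ need not be invariant. Let $U\subset X$ be a non-empty invariant open subset with a good quotient $\pi:U\to Y$, and assume that $Y$ is quasi-projective. Then there is a CY pair $(Y,B_Y)$. Furthermore, it can be chosen with the following properties.
\begin{enumerate}
\item The image of $\Nklt(Y,B_Y)$ under the natural map $Y\to Y_0$ lies in $\rho(N)$, where $N=\bigcap_{g\in G}g\cdot\Nklt(X,B)$. In particular, $(Y,B_Y)$ is klt if $(X,B)$ is.
\item Let $\Delta\leq B$ be an invariant $\bQ$-divisor. If a prime divisor $D\subset U$ dominates a prime divisor $Q\subset Y$, and has multiplicity $e$ in the pullback of $Q$ over its generic point, then
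\[
\coeff_QB_Y\geq1-\frac{1-\coeff_D\Delta}{e}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Construct $m$, $P$, $s_{\rm un}$ and $\cB$ as in Section \ref{S:universal}, and $F$ as in Section \ref{S:generic}. Choose a small $\epsilon$, with all $\epsilon_i<1$, for which Proposition \ref{P:generic} holds for both $V=X_0$ and $V=U$. Put $W=X\times F$. The action of $G$ on $W$ is generically free, because it is so on the last factor of $F$.

\medskip\noindent
\textit{Step 1: Two quotients of $W$.}
\medskip

Let $W_1=(U\times F)^{\rm ss}$ and $Z_1=Z_U$. By Proposition \ref{P:generic}, $W_1\to Z_1$ is a geometric quotient with finite stabilizers, and $f:Z_1\to Y$ is a contraction.

Let $W_0\subset W$ be the preimage of $(X_0\times F)^{\rm ss}$. It is non-empty and has finite stabilizers. We claim that it has a geometric good quotient $Z_0$ that is projective over $Y_0$.

Since $X$ is normal, the morphism $W_0\to(X_0\times F)^{\rm ss}$ has a linearized relatively ample line bundle. Let $Z_0$ be the relative $\Proj$, over $Z_{X_0}$, of its algebra of invariant sections. By the slice theorem, \'etale locally over $Z_{X_0}$ the morphism has the form $G\times^\Gamma R'\to G\times^\Gamma R$, where $\Gamma$ is finite and $R'\to R$ is projective. There $Z_0$ is $R'/\Gamma$. So $W_0\to Z_0$ is a geometric good quotient. Both $Z_0\to Z_{X_0}$ and $Z_{X_0}\to Y_0$ are projective, which proves the claim.

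The varieties $Z_0$ and $Z_1$ are birational over $Y_0$, as both have function field $\bC(W)^G$.

\medskip\noindent
\textit{Step 2: An invariant form on $W$.}
\medskip

For a sufficiently divisible even $M$, there is a finite-dimensional space of invariant sections of $ML_\epsilon$ on $X_0\times F$ with no common zero on $(X_0\times F)^{\rm ss}$. Let $\sigma$ be the pullback to $W$ of a general element of this space. Let $\delta_i$ be the canonical section of $\cO(D_i)$. By \eqref{E:L}, the product
\[
s_{\rm un}^{M/m}\cdot\prod_i\delta_i^{M\epsilon_i}\cdot\sigma
\]
is a non-zero invariant global section of $\cO(-MK_W)$. Its inverse is an invariant form $\omega$, and
\begin{equation}\label{E:boundary}
B_{W,\omega}=\tfrac1m\cB+\sum_i\epsilon_iD_i+\tfrac1M\dv(\sigma).
\end{equation}
This divisor is effective on all of $W$.

The first two terms of \eqref{E:boundary} define the product of the pair $(X\times P,\frac1m\cB)$ with the log smooth klt pair $(S^{k+1},\sum\epsilon_iD_i)$. By Proposition \ref{P:universal}, this product is lc, and it is klt away from $N\times F$. On $W_0$, the last term is a general member of a base point free linear system, taken with coefficient less than $1$. By Bertini's theorem, $(W_0,B_{W_0,\omega})$ is lc, and it is klt away from $N\times F$.

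\medskip\noindent
\textit{Step 3: The form $\bar\omega$ defines a CY pair on $Z_1$.}
\medskip

Lemma \ref{L:slice}(1), applied to $W_1$, shows that $B_{Z_1,\bar\omega}\geq0$. Lemma \ref{L:slice}(2), applied to $W_0$, shows that $(Z_0,B_{Z_0,\bar\omega})$ is lc and that its non-klt locus lies over $\rho(N)$.

Let $E$ be a divisor over $Z_1$. Its valuation is non-negative on $\cO(Y_0)$. Since $Z_0$ is proper over $Y_0$, it has a center on $Z_0$ as well, and the two centers have the same image in $Y_0$. Therefore $A_{\bar\omega}(E)\geq0$, and equality is possible only if this image lies in $\rho(N)$. So $(Z_1,B_{Z_1,\bar\omega})$ is a CY pair whose non-klt locus lies over $\rho(N)$.

\medskip\noindent
\textit{Step 4: Descent to $Y$.}
\medskip

Corollary \ref{C:cbf}, applied to $f:Z_1\to Y$, gives a CY pair $(Y,B_Y)$ that satisfies (1).

For (2), let $F'\subset F^{\rm ss}$ be the dense open subset where the last coordinate lies in $\PGL_n$. Then $U\times F'\subset W_1$, and $G$ acts freely on $U\times F'$. The closure of the image of $D\times F'$ is a prime divisor $E\subset Z_1$. By Lemma \ref{L:slice}(3), we have $e(E/Q)=e$, and the coefficient of $E$ in $B_{Z_1,\bar\omega}$ equals that of $D\times F$ in \eqref{E:boundary}. By Proposition \ref{P:universal}, this coefficient is at least $\coeff_D\Delta$. Thus $A_{\bar\omega}(E)\leq1-\coeff_D\Delta$, and (2) follows from \eqref{E:disc} and the inequality $B_Y\geq B_Y^{\rm disc}$.
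\end{proof}

\begin{rem}
The hypothesis that $X$ is projective over an affine variety can not be dropped. If $C$ is a smooth projective curve of genus at least $2$, the complement of the zero section in $T^*C$ has trivial canonical bundle, and its quotient by $\mathbb G_m$ is $C$.
\end{rem}

\begin{rem}
Some form of the log canonical canonical bundle formula is unavoidable, even for tori. Let $f:Z\to Y$ be a contraction of projective varieties with $Z$ of CY type, and let $H_Z$ and $H_Y$ be ample line bundles on $Z$ and $Y$. The total space of $H_Z^{-1}\oplus f^*H_Y^{-1}$ is of CY type, and it is projective and birational over
\[
X=\Spec\bigoplus_{i,j\geq0}H^0(Z,iH_Z+jf^*H_Y).
\]
So $X$ is of CY type. The variety $Y$ is the GIT quotient of $X$ by $\mathbb G_m^2$ for the character $(0,1)$. Thus Theorem \ref{T:main} implies in turn that $Y$ is of CY type.
\end{rem}

\section{Applications}

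\subsection{Affine quotients and good moduli spaces}

\begin{cor}\label{C:affine}
Let a reductive group $G$ act on a normal affine variety $X$, with quotient $\pi:X\to X\git G$. Let $(X,B)$ be an lc pair with $B\geq0$. Then there is an effective $\bQ$-divisor $B'$ such that $(X\git G,B')$ is lc, and is klt outside $\pi\big(\bigcap_gg\cdot\Nklt(X,B)\big)$.
\end{cor}

\begin{proof}
Choose $l\geq2$ such that $l(K_X+B)$ is Cartier. Since $X$ is affine, $-l(K_X+B)$ is generated by finitely many global sections. Adding $1/l$ times the divisor of a general linear combination of them to $B$ gives a CY pair with the same non-klt locus. Now apply Theorem \ref{T:main} with $U=X$.
\end{proof}

This proves Theorem \ref{T:A}. To pass to stacks, we recall a criterion of de Fernex and Hacon \cite[Prop.~7.2]{dFH}. A normal quasi-projective variety $X$ is of lc type if and only if the following holds for some $m\geq1$:
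\begin{quote}
For every divisor $E$ over $X$, there is a local section $s$ of $\cO(-mK_X)$ at the generic point of the center of $E$ such that $A_{1/s}(E)\geq0$.
\end{quote}
If this holds for $m$, then it holds for all multiples of $m$. For fixed $m$, it can be checked on a single log resolution of the fractional ideal $\cO(-mK_X)$, so it is local in the smooth topology. It therefore makes sense for normal algebraic spaces and stacks of finite type, and we take it as the definition of lc type in that setting.

\begin{cor}\label{C:gms}
Let $\cX$ be a normal algebraic stack of finite type over $\bC$ with affine diagonal, and let $\cX\to Y$ be a good moduli space. If $\cX$ is of lc type, then so is $Y$. If $Y$ is also a quasi-projective variety, there is an effective $\bQ$-divisor $B_Y$ such that $(Y,B_Y)$ is lc.
\end{cor}

\begin{proof}
By the local structure theorem of \cite{AHR}, $Y$ has an \'etale cover by finitely many affine schemes $X\git G$, with $G$ reductive and $X$ affine, such that $\cX\times_Y(X\git G)\cong[X/G]$. The morphism $X\to\cX$ is smooth, so $X$ is normal and of lc type. Replacing $X$ by a connected component and $G$ by the stabilizer of that component, we may assume that $X$ is irreducible. Corollary \ref{C:affine} shows that $X\git G$ is of lc type, and the criterion above gives both claims.
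\end{proof}

\subsection{Projective quotients and compactifications}

\begin{cor}
Let a reductive group $G$ act on a projective variety $X$, and let $(X,B)$ be a CY pair.
\begin{enumerate}
\item For every linearized ample line bundle with $X^{\rm ss}\neq\emptyset$, the quotient $X^{\rm ss}\git G$ is of CY type.
\item Let $D\leq B$ be a reduced invariant divisor that is the support of an effective ample divisor. Then the affine variety $(X\setminus D)\git G$ is an open subset of a projective CY pair $(Y,B_Y)$ in which every divisor at infinity has coefficient $1$.
\end{enumerate}
\end{cor}

\begin{proof}
The first claim is Theorem \ref{T:main} with $U=X^{\rm ss}$.

For the second, choose an invariant effective ample Cartier divisor with support $D$, and let $Y=X^{\rm ss}\git G$ for the resulting linearization. A power of the canonical section descends to $Y$, and its non-vanishing locus is $(X\setminus D)\git G$. The preimage of the complement is $D\cap X^{\rm ss}$, so every prime divisor at infinity is dominated by a component of $D$. Now apply Theorem \ref{T:main}(2) with $\Delta=D$.
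\end{proof}

\subsection{Invariants of unipotent radicals}

\begin{cor}
Let a connected reductive group $G$ act on an affine variety $X$ of lc type, and let $R\subset G$ be the unipotent radical of a parabolic subgroup. Then $\Spec\cO(X)^R$ is of lc type.
\end{cor}

\begin{proof}
The algebra $\cO(G)^R$ is finitely generated, and $\cO(X)^R=(\cO(X)\otimes\cO(G)^R)^G$; see \cite{Gr}. The normal affine variety $V=\Spec\cO(G)^R$ is spherical for the product of $G$ and a Levi subgroup, so it is of klt type \cite[Sect.~5]{AB}. Hence $X\times V$ is of lc type, and Corollary \ref{C:affine} applies.
\end{proof}

\end{document}
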